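\documentclass[11pt]{amsart}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1.}}

\title{Superdiffusivity of lattice geodesics and directed polymers in almost every direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that optimal paths in a general i.i.d.\ environment on $\Z^2$ are superdiffusive in almost every direction. We assume no exact solvability, no continuous symmetry and nothing about the limit shape. Put $w_n=n^{3/5}(\log n)^{-14}$. For almost every line through the origin, almost surely for all large $n$:
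\begin{itemize}
\item in first and last passage percolation, no geodesic stays within distance $w_n$ of the line from time $0$ to time $n$;
\item a directed polymer, at any temperature, does so with quenched probability at most $\exp(-n^{1/5}/2)$.
\end{itemize}
For first passage percolation on $\Z^d$ we also show that, in almost every direction, the wandering exponent is at least $1/(d-1)$ when $d\ge3$, and at least $(1+\chi)/2$ when the fluctuation exponent $\chi$ is positive. Both proofs adapt a device of Barraquand, Corwin and Dimitrov for replacing two free endpoints by fixed ones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Transversal fluctuations on the lattice}

First passage percolation, last passage percolation and the directed polymer are the basic lattice models of a path that optimizes its route through a random medium. In the plane, such a path of length $n$ is expected to stray a distance $n^{2/3}$ from a straight line. This is known for a few exactly solvable models \cite{Joh00,BCS06,Sep12}. For general weights it has been a long-standing problem to show that the path is even \emph{superdiffusive}, meaning that its wandering exponent exceeds $1/2$; see \cite{LNP96,ADH17,Com17}. In this paper we prove superdiffusivity in almost every direction.

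We write vertices of $\Z^2$ as $(t,x)$, and call $t$ the time and $x$ the height.

\begin{definition}\label{DefModels}
Let $(\tau_z)$ be i.i.d.\ real random variables, called \emph{costs}, whose law $\mu$ is not a point mass. Let $r\in[-\infty,\infty)$ be the infimum of the support of $\mu$. We consider three models.
\begin{itemize}
\item[(F)] \emph{First passage percolation.} Costs sit on nearest-neighbor edges, and paths are arbitrary nearest-neighbor paths. We assume $r\ge0$, $\E\tau_z<\infty$ and $\mu(\{r\})<1/2$. Every real slope is \emph{admissible}.
\item[(L)] \emph{Last passage percolation}, with weights $-\tau_z$. Costs sit on vertices, and paths take steps $(1,0)$ or $(1,1)$. We assume $\E|\tau_z|^3<\infty$ and $\mu(\{r\})<1/2$. The admissible slopes are those in $(0,1)$.
\item[(P)] \emph{The directed polymer}, with the temperature absorbed into $\mu$. Paths and admissible slopes are as in (L). We assume only $\E|\tau_z|^3<\infty$.
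\end{itemize}
The cost $\tau(\pi)$ of a path is the sum of the costs of its edges in (F), and of its vertices other than the first in (L) and (P). In (F) and (L), a \emph{geodesic} is a path of least cost between its endpoints. In (P), the \emph{polymer measure} between two vertices gives each path joining them a probability proportional to $e^{-\tau(\pi)}$. We define the \emph{cylinder}
\[
\cC(n,w,v)=\{(t,x)\in\Z^2:\ 0\le t\le n,\ |x-vt|\le w\}.
\]
A \emph{crossing} of the cylinder is a path inside it from time $0$ to time $n$.
\end{definition}

The condition on $\mu(\{r\})$ holds for every continuous law. Some such condition is needed at zero temperature, since a large atom at $r$ produces directed paths made entirely of minimal costs. Throughout we put
\[
w_n=n^{3/5}(\log n)^{-14}.
\]

\begin{theorem}\label{T1}{\bf[Geodesics]}
Consider model {\rm(F)} or {\rm(L)}. For Lebesgue-almost every admissible $v$, almost surely for all large $n$, every crossing of $\cC(n,w_n,v)$ costs at least $n^{1/5}/2$ more than a geodesic with the same endpoints.
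\end{theorem}

In particular, for large $n$ every geodesic from $(0,0)$ to $(n,\fl{vn})$ contains a vertex with $|x-vt|>w_n$. The endpoints of a crossing are arbitrary, so the theorem also constrains infinite geodesics.

\begin{theorem}\label{T2}{\bf[Polymers]}
Consider model {\rm(P)}. For Lebesgue-almost every $v\in(0,1)$, almost surely for all large $n$, every polymer measure between a vertex at time $0$ and a vertex at time $n$ gives probability at most $\exp(-n^{1/5}/2)$ to the crossings of $\cC(n,w_n,v)$.
\end{theorem}

Our last result concerns first passage percolation on $\Z^d$, $d\ge2$. Let $T(x,y)$ be the least cost of a path from $x$ to $y$, and let $g(v)=\lim_n n^{-1}\E T(0,\fl{nv})$ for $v\in\R^d$. In the spirit of \cite{NP95}, define
\begin{align*}
\xi(v)&=\inf\Big\{\gamma>0:\ \liminf_{n\to\infty}\P\big(\text{some geodesic from $0$ to $\fl{nv}$ stays within $n^\gamma$ of $\R v$}\big)>0\Big\},\\
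\chi(v)&=\inf\Big\{a>0:\ \P\big(T(0,\fl{nv})>ng(v)+n^a\big)=O(n^{-p})\text{ for every }p\Big\}.
\end{align*}
Both exponents are always well defined. Theorem \ref{T1} gives $\xi(v)\ge3/5$ for almost every $v\in\R^2$. Let $p_c(d)$ be the bond percolation threshold of $\Z^d$, so that $p_c(2)=1/2$.

\begin{theorem}\label{T3}{\bf[All dimensions]}
Suppose that the edge costs are nonnegative, have a finite exponential moment, and satisfy $\mu(\{r\})<p_c(d)$. Then for Lebesgue-almost every $v\in\R^d$,
\[
\xi(v)\ge\frac{1+\chi(v)}2\quad\text{if }\chi(v)>0,\qquad\text{and}\qquad \xi(v)\ge\frac1{d-1}\quad\text{if }d\ge3 .
\]
In particular $\xi(v)\ge1/2$ when $d=3$.
\end{theorem}

The closest earlier work is that of Licea, Newman and Piza \cite{LNP96}. They proved $\xi\ge1/(d+1)$ for lattice first passage percolation. They obtained the bounds $1/2$, and $3/5$ in the plane, for modified versions of the exponent. We know of no earlier unconditional bound above $1/3$ for the exponent $\xi$ of point-to-point lattice geodesics with general weights. The bound $3/5$ is known in continuous-space models, where rotations or shears are available \cite{Wut98,Pet00,BTV08}.

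The relation $\chi=2\xi-1$ was proved by Chatterjee \cite{Cha13} and by Auffinger and Damron \cite{AD13,AD14}, assuming that the exponents exist in a strong sense. Basu, Sidoravicius and Sly \cite{BSS23} established scaling relations for rotationally invariant models. Two recent preprints exclude bigeodesics in the plane \cite{OA26a} and prove strict convexity and differentiability of the limit shape for exponential weights \cite{OA26b}. We do not use them.

The number $3/5$ comes from a familiar balance. The cost of a path in a cylinder of length $n$ and width $w$ fluctuates by at least $\sqrt{n/w}$ \cite{WA90,NP95}. Moving to a neighboring cylinder should cost about $w^2/n$. The move pays off when $w\ll n^{3/5}$, and at $w=n^{3/5}$ both quantities equal $n^{1/5}$. On the lattice the difficulty is to justify the estimate $w^2/n$. No symmetry relates nearby slopes, and the limit shape is only known to describe the mean cost up to an error much larger than $n^{1/5}$.

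\subsection{Ideas in the proof}

Our starting point is the paper \cite{BCD21}, where the free energy of the log-gamma polymer is maximized over both endpoints. Lacking control of two moving endpoints at once, the authors place two fixed points outside the windows in which the endpoints vary. They route a path between the fixed points through the optimizing pair, and so bound the two-parameter maximum by a single point-to-point quantity. In the critical case they also compare many disjoint thin strips. We use these two devices, but without the integrable estimates that accompany them in \cite{BCD21}.

For Theorem \ref{T3} the transfer is direct. If a thin cylinder had a fair chance of containing a cheap crossing, then one of many parallel cylinders would contain one. Joining its endpoints to two fixed points would make the point-to-point cost too small. The joining segments are affordable at almost every $v$, by the theorems of Alexandrov and Lebesgue. Parallel cylinders play a similar role in \cite{Cha13,AD14}.

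In the plane we do better, because a crossing can be spliced into a fixed-endpoint path at vertices where paths intersect. The only loss is a nonnegative quantity $Q$, which measures the strictness of the quadrangle inequality. The mean of $Q$ is a second difference of the \emph{finite-volume} mean cost. Averaged over slopes it telescopes, and gives the order $w^2/n$ with no error term.

We show that if $Q$ is small and three suitably placed cylinders contain nearly optimal crossings, then two different routes between two \emph{fixed} points are nearly tied. Ties are unlikely, and any dense family of cylinders contains such a triple. Hence few cylinders contain nearly optimal crossings.

Path-crossing inequalities for means go back at least to \cite{AW99}, and $Q$ is the increment of the difference profile studied in \cite{BGH21}. Our bound on ties uses the perturbation method of \cite{WA90,NP95}, in a form close to \cite{BC20,DEP24}.

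\subsection{Further questions}

Our theorems leave out a null set of directions that we cannot identify. They therefore say nothing about a prescribed direction, such as an axis or the diagonal. In particular they do not prove superdiffusivity of the symmetric polymer with a free endpoint. We also fall short of the conjectured exponent $2/3$. Our argument would give a larger exponent if the scale $\sqrt{\ell/w}$ in Lemma \ref{LTie} could be improved by a power. We have not optimized the power of the logarithm in $w_n$.

\subsubsection*{Outline of the paper}
Section \ref{S2} collects the results we cite and proves the bound on ties. Section \ref{S3} contains the proofs of Theorems \ref{T1} and \ref{T2}, and Section \ref{S4} that of Theorem \ref{T3}. Constants $c,C>0$ may change from line to line. They may depend on $\mu$, on $d$, and on the direction or compact set of slopes under consideration.

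\section{Preliminary results}\label{S2}

\subsection{Summary of known results}

\begin{proposition}\cite[Proposition 5.8]{Kes86}\label{PKesten}
Give the edges of $\Z^d$ i.i.d.\ nonnegative weights that vanish with probability less than $p_c(d)$. There are $c,C>0$ such that, with probability at least $1-Ce^{-c\ell}$, every self-avoiding path from the origin with at least $\ell$ edges has total weight at least $c\ell$.
\end{proposition}

\begin{proposition}\cite{Mar02}\label{PMartin}
In models {\rm(L)} and {\rm(P)} we have $\E\max_\pi\sum_{z\in\pi}|\tau_z|\le CL$, where the maximum is over paths with $L\ge1$ steps from the origin.
\end{proposition}

The next result is needed only in Section \ref{S4}.

\begin{proposition}\cite{Kes93,Ale97}\label{PRate}
Under the assumptions of Theorem \ref{T3}, $g$ is a norm. For $x\in\Z^d$ with $|x|\ge2$ and for $0\le s\le c|x|$,
\[
g(x)\le\E T(0,x)\le g(x)+C|x|^{1/2}\log|x|,\qquad
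\P\big(|T(0,x)-\E T(0,x)|>s|x|^{1/2}\big)\le Ce^{-cs}.
\]
Consequently $\chi(v)\le1/2$ for every $v\ne0$.
\end{proposition}

We fix $b_1<b_2$ with $\mu((-\infty,b_1])>0$ and $\mu([b_2,\infty))>0$. A cost is \emph{light} if it is at most $b_1$, and \emph{heavy} if it is at least $b_2$. When $\mu(\{r\})<1/2$ we choose $b_2$ so that $\mu((-\infty,b_2))<1/2$. In Section \ref{S4} we do the same with $p_c(d)$ in place of $1/2$. In these cases, for any given vertex,
\begin{equation}\label{Heavy}
\P(\text{some self-avoiding $\ell$-step path from the vertex has fewer than $c\ell$ heavy costs})\le Ce^{-c\ell}.
\end{equation}
For undirected paths this is Proposition \ref{PKesten}, applied to the indicators of heavy edges. It also shows that the minimal costs considered below are attained. For directed paths, \eqref{Heavy} is a union bound over $2^\ell$ paths.

\subsection{Lowering the costs}

Let $R$ be a finite nonempty set of cost variables and let $s\in(0,1)$. In one \emph{round}, each heavy cost in $R$ is selected independently with probability $s$. Each selected cost is replaced by a fresh sample from $\mu$ conditioned to be light. Let $\tau^i$ be the environment after $i$ rounds.

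\begin{lemma}\label{LRound}
If $is\le\frac12|R|^{-1/2}$, then for every measurable set $E$ of environments,
\begin{equation}\label{Compare}
\P(\tau^i\in E)^2\le C\,\P(\tau\in E)\qquad\text{and}\qquad\P(\tau\in E)^2\le C\,\P(\tau^i\in E).
\end{equation}
Moreover, let $p_z\in[0,1]$, $z\in R$, be functions of $\tau^i$, and let $m$ be the sum of $p_z$ over those $z$ that are heavy in $\tau^i$. Then
\begin{equation}\label{Gain}
\P\Big(\sum_{z\in R}p_z(\tau^i_z-\tau^{i+1}_z)<\tfrac12(b_2-b_1)sm\ \Big|\ \tau^i\Big)\le e^{-sm/8}.
\end{equation}
\end{lemma}

\begin{proof}
The costs $\tau^i_z$, $z\in R$, are i.i.d. Their density $f$ with respect to $\mu$ satisfies $f\ge1/2$ and $|f-1|\le Cis$. Since $\int f\,d\mu=1$, both $\int f^2d\mu$ and $\int f^{-1}d\mu$ are at most $1+C(is)^2$. The $|R|$-th power of this quantity is bounded, so Cauchy--Schwarz gives \eqref{Compare}. A selected cost drops by at least $b_2-b_1$, so \eqref{Gain} is the Chernoff bound for a sum of independent $[0,1]$-valued variables with total mean $sm$.
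\end{proof}

\subsection{Bounds on the probability of a tie}

We now work with the models of Definition \ref{DefModels}. For a set $\cP$ of paths put
\[
T(\cP)=\min_{\pi\in\cP}\tau(\pi)\quad\text{in (F) and (L)},\qquad
T(\cP)=-\log\sum_{\pi\in\cP}e^{-\tau(\pi)}\quad\text{in (P)},
\]
with $T(\emptyset)=\infty$.

Fix integers $0<t_1<t_2<L$ and $w\ge1$, and an affine function $f$. Let $\ell=t_2-t_1$ and
\[
R=\{(t,x):\ t_1\le t\le t_2,\ |x-f(t)|\le w\}.
\]
We identify $R$ with the set of costs inside it, so that $|R|\le Cw\ell$. Fix a vertex at time $0$ and a vertex at time $L$. Let $\cU$ be the set of paths between them that stay in the slab $0\le t\le L$ and contain a subpath in $R$ joining times $t_1$ and $t_2$, in either direction.

\begin{lemma}\label{LTie}
Suppose that $\cU\ne\emptyset$, and let $V$ be any function of the costs outside $R$. Then for $D\ge1$,
\[
\P\big(|T(\cU)-V|\le D\big)^2\le C\big(D\sqrt{w/\ell}+e^{-cD}\big).
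\]
\end{lemma}

\begin{proof}
In (F) and (L), let $p_z$ indicate whether $z$ lies on a minimizer in $\cU$, chosen by a fixed rule. In (P), let $p_z$ be the probability of visiting $z$ under the polymer measure restricted to $\cU$. If costs in $R$ are lowered from $\tau$ to $\tau'$, then $T(\cU)$ drops by at least $\sum_zp_z(\tau_z-\tau'_z)$. In (P) this is Jensen's inequality. Let $m$ be the sum of $p_z$ over heavy $z\in R$.

\step{1} We show that for some $c_1>0$,
\begin{equation}\label{ManyHeavy}
\P(m<c_1\ell)\le Cw/\ell .
\end{equation}
If $\mu(\{r\})<1/2$, this follows from \eqref{Heavy} and a union bound over the vertices of $R$.

Otherwise we are in model (P) and $r$ is finite. Condition on the costs outside $R$. Let $N(\pi)$ be the number of heavy vertices of $\pi$ in $R$, and put
\[
G(u)=\log\sum_{\pi\in\cU}e^{-\tau(\pi)-uN(\pi)},\qquad 0\le u\le1 .
\]
By convexity, $m=-G'(0)\ge G(0)-G(1)$.

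Let $p^u_z$ be the probability of visiting $z$ under these tilted weights. Given all other costs, it has the form $Ae^{-y}/(Ae^{-y}+B)$, where $y=\tau_z+u\mathbf 1\{z\text{ heavy}\}\ge r$. It is therefore largest at $y=r$, and is always at least $e^{-(y-r)}$ times this largest value. Choosing $b_3$ with $\mu([b_2,b_3])>0$, we get
\[
\E\big[p^u_z\mathbf 1\{z\text{ heavy}\}\big]\ge\mu([b_2,b_3])\,e^{-(b_3+1-r)}\,\E p^u_z .
\]
Since $\sum_{z\in R}p^u_z\ge\ell$, summing over $z$ and integrating over $u$ gives $\E[G(0)-G(1)]\ge c\ell$.

Changing $\tau_z$ to $\tau'_z$ changes $G(u)$ by at most $|\tau_z-\tau'_z|+1$. By the Efron--Stein inequality, $G(0)$ and $G(1)$ have variance at most $C|R|\le Cw\ell$. Chebyshev's inequality now gives \eqref{ManyHeavy}.

\step{2} Let $s=C_1D/\ell$, where $C_1$ is a constant with $(b_2-b_1)c_1C_1>4$. Let $M=\fl{|R|^{-1/2}/(2s)}$. If $M=0$, then $D\sqrt{w/\ell}\ge c$ and the lemma is trivial. Otherwise $1/M\le CD\sqrt{w/\ell}$.

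Run $M$ rounds, and let $U_i$ be the value of $T(\cU)$ in the environment $\tau^i$. Say that round $i+1$ fails if $U_i-U_{i+1}\le2D$. By \eqref{ManyHeavy}, \eqref{Compare} and \eqref{Gain}, each round fails with probability at most
\[
q=C\sqrt{w/\ell}+e^{-cD}.
\]
The sequence $U_i$ is nonincreasing and $V$ does not change. So the indices with $|U_i-V|\le D$ are consecutive, and every round between two of them fails. Hence
\[
\sum_{i=0}^M\P(|U_i-V|\le D)\le1+Mq .
\]
By \eqref{Compare}, each term on the left is at least $c\,\P(|U_0-V|\le D)^2$. Dividing by $M$ proves the lemma.
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{S3}

We first deduce both theorems from Proposition \ref{PMain}, an estimate averaged over slopes. Its proof occupies Sections \ref{S32}--\ref{S34}.

\subsection{An estimate averaged over slopes}

Fix an integer $L$ and put $D=L^{1/5}$. Let $T(x,y)=T(\cP)$, where $\cP$ is the set of all paths from $(0,x)$ to $(L,y)$ in the slab $0\le t\le L$.

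Call a cylinder of length $L$, or a vertical translate of one, \emph{good} if the following holds for some $x,y$: its crossings from $(0,x)$ to $(L,y)$ form a nonempty set $\cP$ with
\[
T(\cP)\le T(x,y)+D .
\]
Write $p_{L,w}(y)=\P(\cC(L,w,y/L)\text{ is good})$.

\begin{proposition}\label{PMain}
Let $I$ be a compact interval of admissible slopes. For all large $L$ and all integers $1\le w\le L^{3/5}$,
\[
\frac1L\sum_{y\in\Z\cap LI}p_{L,w}(y)\le C\Big(\frac w{L^{3/5}}\Big)^{1/13}.
\]
\end{proposition}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Let $L$ run over large powers of $2$, and put $w(L)=\fl{3L^{3/5}(\log L)^{-14}}$. Proposition \ref{PMain}, applied to a slightly larger interval, gives
\[
\int_I\sum_Lp_{L,w(L)}(\fl{vL})\,dv\le C\sum_L(\log L)^{-14/13}<\infty .
\]
By Fubini and Borel--Cantelli, for almost every $v$, almost surely only finitely many of the cylinders $\cC_L=\cC(L,w(L),\fl{vL}/L)$ are good.

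Let $n$ be large, with $L\le n<2L$. A crossing of $\cC(n,w_n,v)$, stopped on first reaching time $L$, is a crossing of $\cC_L$. In (F) and (L), we can replace this initial portion so as to save more than $L^{1/5}\ge n^{1/5}/2$. This proves Theorem \ref{T1}.

In (P), condition the polymer on its height at time $L$. Its initial portion then follows a point-to-point polymer measure, so it stays in $\cC_L$ with probability at most $e^{-L^{1/5}}$. This proves Theorem \ref{T2}.
\end{proof}

\subsection{Exchanging portions of paths}\label{S32}

In the rest of this section, all paths run from time $0$ to time $L$ inside the slab. We repeatedly use the following principle. Suppose that a map $\cP_1\times\cP_2\to\cP_3\times\cP_4$ conserves the total cost of a pair of paths, and that in model (P) it is injective. Then
\begin{equation}\label{Principle}
T(\cP_3)+T(\cP_4)\le T(\cP_1)+T(\cP_2).
\end{equation}

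Let $x\le x'$ and $y\le y'$. By planarity, a path from $x$ to $y'$ and a path from $x'$ to $y$ share a vertex. Swap their tails at the first vertex of the former that lies on the latter. This conserves the total cost, and for directed paths it is an involution. By \eqref{Principle},
\[
Q([x,x'],[y,y']):=T(x,y')+T(x',y)-T(x,y)-T(x',y')\ \ge\ 0 .
\]
In the directed models we use this only when all four terms are finite. The function $Q$ is additive over rectangles, so it increases with the rectangle.

\begin{lemma}\label{LQ}
Let $I$ be a compact interval of admissible slopes. For large $L$ and integers $1\le H\le160L^{3/5}$,
\[
\sum_{y\in\Z\cap LI}\E\,Q([0,H],[y,y+H])\le CH^2 .
\]
\end{lemma}

\begin{proof}
Put $\phi(y)=\E T(0,y)$. By translation invariance, the summand equals $\phi(y+H)+\phi(y-H)-2\phi(y)$. The case $H=1$ shows that $\phi$ is convex.

On any compact range of admissible slopes we have $|\phi(y)|\le CL$. This is immediate in (F), and follows from Proposition \ref{PMartin} in (L) and (P). By convexity, the increments of $\phi$ are bounded on a neighborhood of $I$. The nonnegative second differences
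\[
\phi''(z)=\phi(z+1)+\phi(z-1)-2\phi(z)
\]
therefore have bounded sum there. Finally, the summand equals $\sum_z(H-|z-y|)^+\phi''(z)$, and $\sum_y(H-|z-y|)^+=H^2$.
\end{proof}

We need a second way of exchanging portions. A \emph{curtain} is a set
\[
K=\{(t,x):\ t_1\le t\le t_2,\ x\le f(t)+w\},\qquad 0<t_1<t_2<L,
\]
with $f$ affine. Given paths $\pi$ and $\rho$ that meet, let $A$ and $B$ be the first and last vertices of $\rho$ that lie on $\pi$. Exchange the portions of the two paths between $A$ and $B$, reversing them if necessary in model (F). This produces paths $\pi'$ and $\rho'$, with the endpoints of $\pi$ and $\rho$ respectively. If $\pi$ and $\rho$ do not meet, put $\pi'=\pi$ and $\rho'=\rho$. This operation also conserves the total cost, and for directed paths it is an involution.

\begin{lemma}\label{LCurtain}
Suppose that $\pi$ avoids the curtain $K$, and that $\rho$ starts and ends at least as high as $\pi$ does. Then $\rho'$ avoids $K$, and $\pi'$ contains every subpath of $\rho$ that lies in $K$, possibly reversed.
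\end{lemma}

\begin{proof}
Suppose that $\rho$ reached $K$ from its starting point without meeting $\pi$. Continuing vertically downward inside $K$, we would obtain a curve in the slab that is disjoint from $\pi$. It would join a point of the left boundary above the start of $\pi$ to points arbitrarily far below. This contradicts the Jordan curve theorem. The same argument applies from the other endpoint of $\rho$.

So if $\rho$ visits $K$ at all, then it meets $\pi$, and all its visits to $K$ occur between $A$ and $B$. Both claims follow.
\end{proof}

\subsection{Three good cylinders force a tie}\label{S33}

Let $w\le L^{3/5}$ be a positive integer. Put
\[
\eta=wL^{-3/5},\qquad k=\lceil\eta^{-1/13}\rceil,\qquad h=20kw,\qquad H=(k+1)h .
\]
Then $k\le2L^{3/65}$ and $H\le160L^{3/5}$. Fix an integer $y$ with $y/L$ in a compact interval of admissible slopes, and write $Q_y=Q([0,H],[y,y+H])$.

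For $P=(i,j)\in\{1,\dots,k\}^2$, let $f_P$ be the affine function with $f_P(0)=ih$ and $f_P(L)=y+jh$. Define
\[
\cC_P=\{(t,x):\ 0\le t\le L,\ |x-f_P(t)|\le w\}.
\]
Its crossings start in $[0,H]$ and end in $[y,y+H]$. It is good with probability $p_{L,w}(y+(j-i)h)$.

We use the time window
\[
t_1=\Big\lceil\Big(\frac12-\frac1{8k}\Big)L\Big\rceil,\qquad t_2=\Big\lfloor\Big(\frac12-\frac1{16k}\Big)L\Big\rfloor,
\]
whose length is at least $L/(20k)$ for large $L$. Let $R_P$ be the part of $\cC_P$ in this window. Let $K_P\supset R_P$ be the curtain defined by $f_P$ and the same window. The fixed endpoints attached to $P$ are
\[
x_0=(i-\tfrac12)h,\qquad y_0=y+(j-\tfrac12)h .
\]
They lie just below the two ends of $\cC_P$.

Let $U_P=T(\cU)$, where $\cU$ is the set of paths from $x_0$ to $y_0$ that contain a subpath in $R_P$ joining times $t_1$ and $t_2$. Let $V(x,x')$ be the value of $T$ on the set of paths from $x$ to $x'$ that avoid $K_P$, and put $V_P=V(x_0,y_0)$. We say that there is a \emph{tie at $P$} if $U_P$ and $V_P$ are finite and $|U_P-V_P|\le4D$.

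The variable $V_P$ does not involve the costs in $R_P$, so Lemma \ref{LTie} applies. We have $D\sqrt{kw/L}=\sqrt{k\eta}$, and $e^{-cD}\le C\sqrt\eta$ because $\eta\ge L^{-3/5}$. Therefore
\begin{equation}\label{TieBound}
\P(\text{tie at }P)\le C(k\eta)^{1/4}.
\end{equation}

\begin{lemma}\label{LThree}
If $Q_y\le D$ and more than $5k$ of the cylinders $\cC_P$ are good, then there is a tie at some $P$.
\end{lemma}

\begin{proof}
\step{1} We select three good cylinders. For $P=(i_P,j_P)$ write $s_P=i_P+j_P$. From each level set of $s$, discard the good index with the largest first coordinate. More than $3k$ good indices remain.

The remaining indices cannot be totally ordered by the coordinatewise order on the pairs $(i_P,s_P)$, because $i_P+s_P$ takes fewer than $3k$ values. So two of them, $a$ and $P$, satisfy
\[
i_a<i_P,\qquad s_a>s_P .
\]
Since $P$ was not discarded, there is also a good index $b$ with
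\[
i_b>i_P,\qquad s_b=s_P .
\]
In particular $i_a<i_P<i_b$ and $j_a>j_P>j_b$.

For $t$ in the window put $u=t/L$. Then $u\ge3/8$ and $\frac1{8k}\le1-2u\le\frac1{4k}$. Hence
\begin{align*}
f_b(t)-f_P(t)&=h(i_b-i_P)(1-2u)\ge\frac h{8k}>2w,\\
f_a(t)-f_P(t)&=h\big[(s_a-s_P)u-(i_P-i_a)(1-2u)\big]\ge\frac h8>2w .
\end{align*}
Thus $\cC_a$ and $\cC_b$ are both disjoint from $K_P$.

For $e\in\{a,P,b\}$, let $\cP_e$ be a set of crossings from $x_e$ to $y_e$ which shows that $\cC_e$ is good. Since $h>2w$,
\begin{equation}\label{Order}
x_a\le x_0\le x_P\le x_b,\qquad y_b\le y_0\le y_P\le y_a .
\end{equation}

\step{2} We construct a cheap route above the curtain. By \eqref{Order}, each path in $\cP_a$ meets each path in $\cP_b$. Swapping tails gives a path from $x_a$ to $y_b$ and a path from $x_b$ to $y_a$. The first of these lies in $\cC_a\cup\cC_b$, so it avoids $K_P$. By \eqref{Principle},
\[
V(x_a,y_b)+T(x_b,y_a)\le T(x_a,y_a)+T(x_b,y_b)+2D .
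\]
Rearranging, we find
\[
V(x_a,y_b)-T(x_a,y_b)\le Q([x_a,x_b],[y_b,y_a])+2D\le3D .
\]

Now apply Lemma \ref{LCurtain} with $\pi$ a path from $x_a$ to $y_b$ avoiding $K_P$, and $\rho$ any path from $x_0$ to $y_0$. By \eqref{Principle},
\[
V_P+T(x_a,y_b)\le V(x_a,y_b)+T(x_0,y_0).
\]
Hence $0\le V_P-T(x_0,y_0)\le3D$.

\step{3} We splice the crossings of $\cC_P$ into paths with the fixed endpoints. Apply Lemma \ref{LCurtain} with $\pi$ a path from $x_0$ to $y_0$ avoiding $K_P$, and with $\rho\in\cP_P$. The path $\rho$ contains a subpath in $R_P$ from time $t_1$ to time $t_2$, so $\pi'\in\cU$. By \eqref{Principle},
\[
U_P+T(x_P,y_P)\le V_P+T(\cP_P)\le V_P+T(x_P,y_P)+D .
\]
Together with Step 2 this gives $0\le U_P-T(x_0,y_0)\le4D$. So there is a tie at $P$.
\end{proof}

\subsection{Proof of Proposition \ref{PMain}}\label{S34}

By Lemma \ref{LThree} and \eqref{TieBound}, the expected fraction of good cylinders satisfies
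\[
\frac1{k^2}\sum_{i,j=1}^kp_{L,w}\big(y+(j-i)h\big)\le\frac5k+\frac{\E Q_y}D+Ck^2(k\eta)^{1/4}.
\]
Let $I'$ be a compact interval of admissible slopes that contains $I$ in its interior. Sum the last inequality over $y\in\Z\cap LI'$. Since $kh=o(L)$, each point of $\Z\cap LI$ appears on the left once for every pair $(i,j)$. Lemma \ref{LQ} then gives
\[
\frac1L\sum_{y\in\Z\cap LI}p_{L,w}(y)\le C\Big(\frac1k+\frac{H^2}{LD}+k^{9/4}\eta^{1/4}\Big).
\]
Here $H^2/(LD)\le Ck^4\eta^2$ and $\eta^{-1/13}\le k\le2\eta^{-1/13}$. Each of the three terms is thus at most $C\eta^{1/13}$. \qed

\section{Proof of Theorem \ref{T3}}\label{S4}

In this section $T(x,y)$ is the unrestricted passage time between $x,y\in\Z^d$.

\subsection{Typical directions}

For rational $a>0$ and integer $p\ge1$ define
\[
F_{a,p}(v)=\sup_{n\ge1}\,n^p\,\P\big(T(0,\fl{nv})>ng(v)+n^a\big).
\]
This is finite whenever $a>\chi(v)$. Call $v\ne0$ \emph{typical} if the following two conditions hold.
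\begin{enumerate}
\item The norm $g$ has a gradient $\lambda$ at $v$, viewed as a linear functional, and $g(u)\le\lambda(u)+C|u-v|^2$ for $u$ near $v$.
\item Whenever $F_{a,p}(v)<\infty$, there is an integer $M$ such that $v$ is a Lebesgue density point of $\{F_{a,p}\le M\}$.
\end{enumerate}
Almost every $v$ is typical. Condition (1) follows from Alexandrov's theorem on the almost everywhere twice differentiability of convex functions, together with the identity $\lambda(v)=g(v)$. Condition (2) follows from the Lebesgue density theorem, applied to countably many sets.

\begin{lemma}\label{LJoin}
Let $v$ be typical and let $a>\chi(v)$ be rational. Let $\varrho=\varrho(m)\ge1$ satisfy $\varrho/m\to0$. Then for every $p$, uniformly over $x\in\Z^d$ with $|x-mv|\le\varrho$,
\[
\P\big(T(0,x)>\lambda(x)+3m^a+C\varrho^2/m\big)=O(m^{-p}).
\]
\end{lemma}

\begin{proof}
Put $m'=\fl{m/2}$ and $u=x/(2m')$, so that $|u-v|\le C\varrho/m$. For large $m$, the set in condition (2) fills more than half of the ball of radius $\varrho/m$ around $u$. It therefore contains two points $u\pm\delta$ of this ball.

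The vector $x$ differs from $\fl{m'(u+\delta)}+\fl{m'(u-\delta)}$ by a bounded vector. By subadditivity, translation invariance and the exponential moment, outside an event of probability $O(m^{-p})$ we have
\[
T(0,x)\le m'g(u+\delta)+m'g(u-\delta)+3m^a .
\]
By condition (1), the first two terms add up to at most $\lambda(x)+C\varrho^2/m$.
\end{proof}

\begin{proposition}\label{PHigh}
Let $v$ be typical, let $\gamma\in(0,1)$, and put
\[
\beta=\max\Big\{\chi(v),\ \frac{1-(d-1)\gamma}2\Big\}.
\]
If $\beta>\max\{0,2\gamma-1\}$, then $\xi(v)\ge\gamma$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T3}]
The hypothesis of Proposition \ref{PHigh} holds for every $\gamma<(1+\chi(v))/2$ when $\chi(v)>0$. It holds for every $\gamma<1/(d-1)$ when $d\ge3$.
\end{proof}

\subsection{Proof of Proposition \ref{PHigh}}

By Proposition \ref{PRate} we have $\beta\le1/2$, and hence $\gamma<3/4$. Fix $\eps\in(0,1/10)$ with $2\gamma-1+4\eps<\beta$. Put $\eta=\eps\beta/100$, and fix a rational $a\in(\chi(v),\beta+\eta)$. For a large integer $N$ let
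\[
m=\fl{N^{1-\eps}},\qquad n=N-2m,\qquad w=N^\gamma,\qquad J=\fl{N^\eps}.
\]
These choices ensure that
\begin{equation}\label{Cheap}
Jw=o(m)\qquad\text{and}\qquad m^a+(Jw)^2/m=o(N^{\beta-2\eta}).
\end{equation}

Put $t(x)=\lambda(x)/g(v)$, and let $c_*$ be the largest change of $t$ along an edge. Let $X$ be the least cost of a path inside
\[
\cC=\{x\in\Z^d:\ 0\le t(x)\le n,\ |x-t(x)v|\le w\}
\]
from $\{t\le c_*\}$ to $\{t\ge n-c_*\}$. We again call such paths crossings. An event is \emph{overwhelmingly likely} if its complement has probability $O(N^{-p})$ for every $p$.

\step{1} We pass from free endpoints to fixed ones. Suppose that a real number $\sigma=\sigma(N)$ satisfies
\[
\P(X\le ng(v)+\sigma)\ge N^{-\eps/2}.
\]
We claim that it is then overwhelmingly likely that
\begin{equation}\label{Fixed}
T(0,\fl{Nv})\le Ng(v)+\sigma+N^{\beta-2\eta}.
\end{equation}

Take a unit vector $e$ with $t(e)=0$. The translates $\cC+\fl{mv+3jwe}$, for $1\le j\le J$, are disjoint, so their crossing costs are independent. With probability at least $1-\exp(-JN^{-\eps/2})$, one of them has a crossing of cost at most $ng(v)+\sigma$.

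Let $x$ and $y$ be the endpoints of this crossing. Both $x$ and $\fl{Nv}-y$ lie within $CJw$ of $mv$, and $\lambda$ is at most $mg(v)+C$ at each of them. There are only polynomially many possibilities for $x$ and $y$. By Lemma \ref{LJoin}, a union bound and \eqref{Cheap}, it is overwhelmingly likely that
\[
T(0,x)+T(y,\fl{Nv})\le2mg(v)+N^{\beta-2\eta}
\]
for all of them. Concatenating the three paths gives \eqref{Fixed}.

\step{2} We show that for infinitely many $N$,
\begin{equation}\label{Costly}
\P\big(X\le ng(v)+N^{\beta-\eta}\big)\le N^{-\eps/5}.
\end{equation}
Suppose that this fails for all large $N$. If $\beta=\chi(v)$, then Step 1 with $\sigma=N^{\beta-\eta}$ gives $\chi(v)\le\beta-\eta$, a contradiction.

Otherwise $\beta=(1-(d-1)\gamma)/2$. Let $R$ be the set of edges of $\cC$, and perform one round with $s=\frac12|R|^{-1/2}$. Then $sn\ge cN^\beta$. By \eqref{Heavy}, it is overwhelmingly likely that every crossing contains at least $cn$ heavy edges. Applying \eqref{Gain} to a minimizing crossing, we see that the round is overwhelmingly likely to lower $X$ by at least $cN^\beta$. By \eqref{Compare}, for large $N$,
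\[
\P\big(X\le ng(v)-cN^\beta\big)\ge cN^{-2\eps/5}\ge N^{-\eps/2}.
\]
By Step 1, it is overwhelmingly likely that $T(0,\fl{Nv})\le Ng(v)-cN^\beta$. Since $\E T(0,\fl{Nv})^2\le CN^2$, this contradicts the bound $\E T(0,\fl{Nv})\ge Ng(v)-C$ from Proposition \ref{PRate}.

\step{3} We place copies of $\cC$ end to end. Take $N$ satisfying \eqref{Costly}. Let $K=\fl{N^{\eps/8}}$ and $L=K(n+C_1)$, where the integer constant $C_1$ is so large that the translates
\[
\cC+\fl{k(n+C_1)v},\qquad 0\le k<K,
\]
occupy disjoint ranges of $t$, all below $t(\fl{Lv})$. If $c$ is small enough, a path from $0$ to $\fl{Lv}$ that stays within distance $cw$ of $\R v$ contains a crossing of each translate.

By \eqref{Costly}, outside an event of probability at most $KN^{-\eps/5}\to0$, every such path costs at least
\[
K\big(ng(v)+N^{\beta-\eta}\big)\ge Lg(v)+\tfrac12KN^{\beta-\eta}.
\]
We have $\frac\eps8(1-\beta-\eta)>2\eta$, and therefore $L^a=o(KN^{\beta-\eta})$. On the other hand, $T(0,\fl{Lv})\le Lg(v)+L^a$ with probability tending to $1$, because $a>\chi(v)$.

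So along our sequence of scales, with probability tending to $1$, no geodesic from $0$ to $\fl{Lv}$ stays within $cN^\gamma$ of $\R v$. Since $L$ is of order $N^{1+\eps/8}$, we get $\xi(v)\ge\gamma/(1+\eps/8)$. Letting $\eps\to0$ completes the proof. \qed

\end{document}
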